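# Rigidity of non-ordinary $p$-adic cohomology classes of Bianchi groups

Claude

*Autonomous unpublished manuscript*

In [Ash-Pollack-Stevens 08] a cuspidal Hecke eigenclass is called $p$-adically rigid if, twists aside, it lies in no $p$-adic family with a Zariski dense set of classical members. The conjecture made there is that on $GL(3)$ only essentially self-dual classes can fail to be rigid. There is a parallel conjecture for $GL(2)$ over an imaginary quadratic field $F$: the only classical families are CM families and twists of base changes ([Calegari-Mazur 09]; see [Barrera-Williams 21] for finite slope).

The evidence for cuspidal classes has come from machine computations, one class at a time, in the first two of these papers and in [Serban 19] and [Rawson 24]. Ash, Pollack and Stevens expected non-ordinary classes to be beyond their method, because one cannot control the size of a non-ordinary family. In this paper we prove a general rigidity theorem for non-ordinary classes on $GL(2)/F$.

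**Theorem 0.1.** *Let $p\ge 11$ split in $F$ as $\mathfrak p\bar{\mathfrak p}$. Let $\varphi$ be a cuspidal Hecke eigenpacket for $GL(2)/F$ of weight $k\ge2$, level $\Gamma_1(\mathfrak n)\cap\Gamma_0(p)$ and character $\epsilon$, with $\mathfrak n$ prime to $p$. If $\varphi$ is not ordinary, then it is $p$-adically rigid unless*
$$\varphi(U_{\mathfrak p})^2/\epsilon(\mathfrak p)=\varphi(U_{\bar{\mathfrak p}})^2/\epsilon(\bar{\mathfrak p}).$$

Thus a non-ordinary class that deforms must look, at $p$, like a twist of a base change. There is no hypothesis on the residual Galois representation or on the size of the slopes. Letting $p$ vary gives a global statement.

**Corollary 0.2.** *Let $\pi$ be a Bianchi newform of weight $k\ge 2$ which is neither CM nor a twist of a base change. For a set of split primes $p$ of relative density one, every non-ordinary $p$-stabilization of $\pi$ is $p$-adically rigid, for every embedding of the coefficients in $\overline{\mathbb Q}_p$.*

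Conversely, by Coleman's theory, a twist of a base change has a non-ordinary stabilization that deforms at almost every split prime. So among non-CM forms, rigidity detects base change. We do not obtain the full conjecture. Nothing is proved here about ordinary classes, inert primes or $GL(3)$, and for an individual $p$ our conclusion concerns only the places above $p$.

Our method is to continue a hypothetical family over all of weight space. The main tool is the ghost conjecture of [Bergdall-Pollack 19], proved for reducible and sufficiently generic residual representations in [LTXZ 23]. We apply it to auxiliary eigencurves over $\mathbb Q$, whose residual representations differ from those of the family. The family cannot meet these curves, so they act as walls confining its slopes. The walls force the family through very many points that are Steinberg at both primes. A Blaschke-type argument then shows that a bounded function vanishing at those points is zero.

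The function $\mathcal L$ in §4 is a form of the Greenberg-Stevens $\mathcal L$-invariant, whose relation to the ghost series is studied in [An 24]. Our other global input is a finiteness statement resting on [Fu 24] and [Ardakov-Wadsley 14].

Section 1 defines deformations and rigidity, and Section 2 proves the finiteness statement. Section 3 collects facts about the ghost series. In Section 4 we build the walls, and in Section 5 we use them to compare the slopes at $\mathfrak p$ and $\bar{\mathfrak p}$. Section 6 deduces Theorem 0.1 from a lemma proved in Section 7. The corollary and some examples are in Section 8.

## Section 1: Eigenpackets and Deformations

Fix $p,\mathfrak n,\epsilon$ as above and a class $k_0$ modulo $p-1$. Let $v$ be the valuation with $v(p)=1$.

**Definition 1.1.** A *classical eigenpacket* of weight $k$ is a $\overline{\mathbb Q}_p$-valued system $\varphi$ of eigenvalues of $U_{\mathfrak p}$, $U_{\bar{\mathfrak p}}$ and the $T_{\mathfrak q}$, $\mathfrak q\nmid p\mathfrak n$, occurring in the cuspidal $H^1$ of level $\Gamma_1(\mathfrak n)\cap\Gamma_0(p)$ and character $\epsilon$, with coefficients in $\mathrm{Sym}^{k-2}\otimes\overline{\mathrm{Sym}}^{k-2}$. Its Hecke polynomials are $Y^2-\varphi(T_{\mathfrak q})Y+\epsilon(\mathfrak q)N\mathfrak q^{k-1}$. It is *ordinary* if $\varphi(U_{\mathfrak p})$ and $\varphi(U_{\bar{\mathfrak p}})$ are both units.

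Up to twist, only these coefficient modules have cuspidal cohomology [Harder 87]. Working modulo twisting, we may therefore use the disc $W$ of parallel weights in the class $k_0$. It is an open unit disc whose coordinate $w$ equals $\exp(p(k-2))-1$ at the weight $k$. Call $w$ *special* if $\log(1+w)\in p\mathbb Z$.

Let $\Pi$ be the completed $H^1$ of tame level $\Gamma_1(\mathfrak n)$, with $\mathbb Q_p$-coefficients. Let $\mathcal E$ be the part of its eigenvariety [Emerton 06] with weight in $W$ and character $\epsilon$. It contains the classical eigenpackets of weight $k\equiv k_0$. Put
$$a=U_{\mathfrak p}/\sqrt{\epsilon(\mathfrak p)},\qquad b=U_{\bar{\mathfrak p}}/\sqrt{\epsilon(\bar{\mathfrak p})},\qquad \alpha=v(a),\qquad\beta=v(b).$$
The map $(w,a,b):\mathcal E\to W\times\mathbb G_m^2$ is finite, and $\alpha,\beta\ge0$. Each $\overline{\mathbb Q}_p$-point is afforded by a locally analytic eigenvector in $\Pi\otimes\overline{\mathbb Q}_p$ on which the integral upper triangular group acts through the weight.

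**Definition 1.2.** An *arithmetic deformation* of a classical eigenpacket $\varphi$ is an irreducible closed curve in $\mathcal E$ through $\varphi$ in which the classical eigenpackets are Zariski dense. We say $\varphi$ is *$p$-adically rigid* if it has no arithmetic deformation, at any tame level.

Through §7, $X$ denotes the normalization of an arithmetic deformation. Enlarging the field of definition, we take it to be geometrically connected. The map $w:X\to W$ is nonconstant, since each weight has finitely many classical eigenpackets.

Let $w$ be non-special and $v(t)>0$. Consider two-dimensional representations of $G_{\mathbb Q_p}$ whose determinant is the character interpolating $\chi_{\rm cyc}^{1-k}$ at $w$, and which have a triangulation whose first parameter is unramified with Frobenius eigenvalue $t$. There is at most one, because the extension is nonsplit and the relevant $\mathrm{Ext}^1$ is a line [Colmez 08]. Call it $V(w,t)$. It is the local representation of any overconvergent eigenform over $\mathbb Q$ with weight $w$, $U_p$-eigenvalue $t$, and tame character trivial at $p$ [Kisin 03].

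**Proposition 1.3.** *There is a semisimple mod $p$ representation $\bar\rho_{\mathfrak p}$ of $G_{\mathbb Q_p}$ which is the semisimplified reduction of $V(w(x),a(x))$ for every $x\in X(\overline{\mathbb Q}_p)$ with $w(x)$ non-special and $\alpha(x)>0$. The same holds for $b$, with a representation $\bar\rho_{\bar{\mathfrak p}}$.*

**Proof.** The Galois pseudocharacters of the classical points interpolate over $X$ [Chenevier 04, §7], with constant reduction. Restrict to $G_{F_{\mathfrak p}}$ and make the unramified twist that removes $\epsilon(\mathfrak p)$.

Some affinoid of $X$ contains classical points of unbounded weight and bounded slope. Those of large weight are crystalline and noncritical with Frobenius eigenvalue $a$, by the local-global compatibility theorem of [AHTW 26]. They are Zariski dense in every larger connected affinoid, and such affinoids exhaust $X$. On a finite cover of each, the pseudocharacter comes from a representation. By [Kedlaya-Pottharst-Xiao 14, Theorem 6.3.13], every specialization is trianguline with the expected parameters, up to algebraic characters. At a non-special weight only one Sen weight is an integer, namely $0$, so there is no ambiguity. $\square$

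From now on we view $W$ and $X$ as Berkovich curves over $\mathbb C_p$; neither has a boundary. We use three standard facts (see [Baker-Payne-Rabinoff 13]).

1. All but finitely many components of the complement of a type 2 point $\xi$ are open discs. If $g$ is analytic on the closure of such a disc and $|g(\xi)|=1$, the number of zeros of $g$ in the disc is the order of vanishing of its reduction in that direction.
2. For nonzero analytic $g$, the function $v(g)$ is piecewise affine and superharmonic. In particular it obeys the *minimum principle*: its minimum on a compact set is attained on the boundary. On a connected open set, a function bounded by $1$ has constant reduction.
3. Let $V\subset W$ be open and connected. A component of $w^{-1}(V)$ on which $\alpha,\beta$ are bounded over compact subsets of $V$ is finite and flat over $V$. It therefore maps onto $V$, and paths lift to it.

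We write $g\equiv g'$ at a point if $v(g/g'-1)>0$ there.

## Section 2: A Finiteness Statement

**Proposition 2.1.** *For $k>2$, $k\equiv k_0$, only finitely many points of $\mathcal E$ of weight $k$ have $\beta<k-1$. The same holds for $\alpha$.*

The other slope is not assumed bounded. We use two theorems about the first congruence subgroup $\Delta$ of $SL_2(\mathbb Z_p)$, namely [Fu 24, Theorems 1.4 and 1.5]. First, if $M$ is a finitely generated $\mathbb Q_p[[\Delta]]$-module of rank $r$, then $\dim H_0(\Delta,M\otimes\mathrm{Sym}^n)=r(n+1)+O(1)$. Second, $\mathbb Q_p[[\Delta]]$ injects into $\widehat U_\lambda$, the $p$-adically completed enveloping algebra of $\mathfrak{sl}_2(\mathbb Z_p)$ with $p$ inverted and the Casimir element set equal to any $\lambda\in\mathbb Z_p$.

**Proof.** We show that the span $\mathcal V$ of the eigenvectors of these points is finite-dimensional. Write $n(z),\bar n(z)$ for the upper and lower unipotent matrices, and $t=\mathrm{diag}(p,1)$. At either prime, an eigenvector $\mathbf v$ with $U$-eigenvalue $u\neq0$ satisfies
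$$u\,\bar n(z)\mathbf v=\sum_{i=0}^{p-1}(1-iz)^{k-2}\,n(i)\,t\,\bar n\!\left(\frac{pz}{1-iz}\right)\mathbf v\qquad(z\in p\mathbb Z_p).$$
By iteration, $z\mapsto\bar n(z)\mathbf v$ is given by a single convergent power series on the disc $v(z)\ge1$.

Apply the $(k-1)$st power of the lowering operator at $\bar{\mathfrak p}$ to $\mathbf v$. The result has slope $\beta-(k-1)<0$, so it vanishes, $\Pi$ being unitary. Hence $\mathbf v$ generates, under the Iwahori subgroup $I$ at $\bar{\mathfrak p}$, the algebraic representation $L$ of weight $k$. So $\mathcal V$ embeds in $\Pi'\otimes\overline{\mathbb Q}_p$, where $\Pi'$ is the subspace of $\mathrm{Hom}_I(L,\Pi)$ on which the central units at $\mathfrak p$ act as in weight $k$.

Let $\Delta$ act at $\mathfrak p$ through its conjugate $t^{-1}\Delta t$. The dual $M$ of $\Pi'$ is finitely generated over $\mathbb Q_p[[\Delta]]$, and we claim it is torsion. Take $k'\ne k$ of the same parity as $k$. Since $SL_2$ acts trivially on completed $H^0$ and $k>2$, Emerton's spectral sequence bounds $\dim\mathrm{Hom}_\Delta(\mathrm{Sym}^{k'-2},\Pi')$ by the dimension of $H^1$ at a fixed level in weight $(k',k)$. There is no cuspidal cohomology in that weight, and the boundary cohomology has bounded dimension [Harder 87]. Fu's first theorem proves the claim.

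For $\mathbf v\in\mathcal V$ and $\mu\in M$, put $\phi_{\mathbf v,\mu}(z)=\langle\mu,\bar n(pz)\mathbf v\rangle$, an analytic function on the closed unit disc. The map $\mu\mapsto\phi_{\mathbf v,\mu}$ is $\Delta$-equivariant, where $\mathfrak{sl}_2$ acts on functions, up to signs, by $\partial$, $2z\partial-(k-2)$ and $z^2\partial-(k-2)z$. This action maps $\widehat U_\lambda$ into the $p$-adically completed Weyl algebra. The map is injective, since the basis elements $e^if^jh^l$, $l\le1$, have independent symbols modulo $p$. By Fu's second theorem, each generator $\mu$ of $M$ yields a nonzero operator
$$D=\sum a_i(z)\partial^i,\qquad a_i\in\mathbb Z_p\langle z\rangle,\quad a_i\to0,$$
which kills $\phi_{\mathbf v,\mu}$ for all $\mathbf v$. As $\mu$ runs over finitely many generators, these functions determine $\mathbf v$. It remains to see that $\ker D$ is finite-dimensional (compare [Garnier 95]).

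Scale $D$ to be nonzero modulo $p$, say of order $d$ there, and choose $z_0$ with $|a_d(z_0)|=1$. Suppose $D\phi=0$, $\phi\neq0$, and $\phi^{(i)}(z_0)=0$ for $i<d$. The derivatives $\phi^{(i)}(z_0)$ tend to zero. Let $m\ge d$ be the least index at which their absolute value is largest. Then the term in $\phi^{(m)}(z_0)$ strictly dominates all others in $(\partial^{m-d}D\phi)(z_0)=0$, which is absurd. So $\dim\ker D\le d$. $\square$

## Section 3: The Ghost Series

Choose $r\in\{2,3\}$ and $r'\not\equiv0$ with $r+2r'+2\equiv k_0\pmod{p-1}$. We use the ghost series $\sum g_n(w)Y^n$ on $W$ attached to the Serre weight $\mathrm{Sym}^r\otimes\det^{r'}$.

Index the weights $k\equiv k_0$ by $m=d_k^{\rm Iw}/2$, and write $d(m)=d_k^{\rm ur}$, in the notation of [LTXZ 22]. Then $k=k(m)$ is $(p-1)m$ plus a constant. Let $w_m\in W$ be the corresponding point. It is defined for every $m\in\mathbb Z_p$, and $v(w_m-w_{m'})=1+v(m-m')$. By definition
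$$g_n(w)=\prod_{m\ge1}(w-w_m)^{\max(0,\ m-d(m)-|n-m|)}.$$
We need four facts from [LTXZ 22]. Slopes and vertices refer to the Newton polygon of the ghost series.

* **(G1)** The function $d$ is nondecreasing, takes each positive integer value at least four times, and satisfies $d(m)=2m/(p+1)+O(1)$. (Propositions 4.1 and 4.7.)
* **(G2)** The set of $w$ at which $n$ is not a vertex is a finite union of closed discs centered at zeros of $g_n$. (Theorem 5.19.)
* **(G3)** For large $m$, the $n$th slope at $w_m$ equals $(k(m)-2)/2$ exactly when $d(m)<n\le2m-d(m)$. (Propositions 4.18(3),(4) and 4.28.)
* **(G4)** For integers $k'\ge2$ with $k'\equiv r+r'+2\pmod{p-1}$, the number $k'-1$ is a slope of multiplicity one at $w=\exp(p(k'-2))-1$. Its position increases by $2$ when $k'$ increases by $p-1$. (Propositions 4.1 and 4.18(1),(2); it is the Atkin-Lehner partner of the unique ordinary slope.)

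Statements about slopes pass from $\mathbb C_p$-points to all points of $W$ by continuity. Implied constants depend only on $p$ unless we say otherwise. Call $n$ *admissible* if it is large and is one of the positions in (G4). The admissible integers are all the large integers of one parity.

Put $h_n=g_n/g_{n-1}$ and $\sigma_n=v(h_n)$. Let $V_n\subset W$ be the set where $n-1$ and $n$ are both vertices, so that $\sigma_n$ is a slope of multiplicity one. By (G2), finite intersections of the $V_n$ are open and connected. The zeros of $g_ng_{n-1}$ are among the $w_m$ with $m$ in
$$Z(n)=\{m\in\mathbb Z:\ m\ge n/2,\ d(m)<n\}.$$
Set
$$e_m(w)=v(w-w_m)-\min(1,v(w)),\qquad A(w)=\int_{\mathbb Z_p}v(w-w_z)\,dz,\qquad\gamma=\frac{(p-1)^2}{2p}.$$
The function $A$ is continuous. If $v(w)<1$, then $e_m(w)=0$ and $A(w)=v(w)$. Otherwise $e_m(w)\ge0$ and $1\le A(w)\le p/(p-1)$, and $A(w)$ tends to $p/(p-1)$ as $\sup_m e_m(w)\to\infty$.

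**Lemma 3.1.** *For an interval $I$ of $L$ integers,*
$$\sum_{m\in I}v(w-w_m)=L\,A(w)+\max_{m\in I}e_m(w)+O(A(w)\log2L).$$
*Consequently $\sigma_n(w)=\gamma A(w)\bigl(n+O(\log n+\max_{m\in Z(n)}e_m(w))\bigr)$.*

**Proof.** We may assume $v(w)\ge1$. For $t\ge0$, the set $\{z\in\mathbb Z_p:e_z(w)>t\}$ is empty or a class modulo $p^{\lfloor t\rfloor+1}$. The number of its elements in $I$ differs from $L$ times its measure by less than $1$, and is at most $1$ once $t>\log_pL$. Integrating over $t$ gives the first formula.

The function $h_n$ has simple zeros at the $w_m$ with $d(m)<n\le m$ and simple poles at those with $m<n\le2m-d(m)$. These intervals have lengths $(p-1)n/2+O(1)$ and $(p-1)n/(2p)+O(1)$, which gives the second formula. $\square$

Let $\Omega_n$ be the complement in $W$ of the open discs
$$e_m(w)>(1+|m-n|)/4,\qquad m\in Z(n),$$
which we call its *holes*. Every $\Omega_n$ contains the Gauss point $\eta$ of the disc $v(w)\ge1$.

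**Lemma 3.2.** *For large $n$ we have $\Omega_n\subset V_n$.*

**Proof.** Suppose first that $e_m(w)\le(1+|m-n|)/4$ for all $m\ge1$. From the definition of $g_n$ and (G1),
$$\sigma_{m+1}-\sigma_m\ge4\min(1,v(w))-2v(w-w_m)=2\bigl(\min(1,v(w))-e_m\bigr).$$
If $m^*$ maximizes $e_m$ on an interval, then $e_m\le v(m-m^*)$ on that interval. So the sum of the $e_m$ over $[n,n+L-1]$ or $[n-L,n-1]$ is at most $(L-1)/(p-1)+(1+L)/4<L$. It is zero if $v(w)<1$. Hence $\sigma_{n-L}<\sigma_n<\sigma_{n+L}$ for all $L\ge1$, and $w\in V_n$.

Now let $B$ be one of the discs making up $W\setminus V_n$, with center $w_m$, $m\in Z(n)$. A general point of $B$ violates the inequality for some $m'$, so all of $B$ does. Either $m'=m$, or $v(m-m')>(1+|m'-n|)/4$, which forces $m'=n+O(\log n)$. In both cases $m'\in Z(n)$, and $B$ lies in a hole. $\square$

**Definition 3.3.** An admissible $n$ is *adapted* to $w$ if
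$$e_m(w)\le\min\bigl(|m-n|/4,\ |m-n|^{1/2}\bigr)\qquad\text{for all }m\in Z(n).$$
In that case $w\in\Omega_n$ and $\sigma_n(w)=\gamma A(w)(n+O(n^{1/2}))$. We call $w$ *$N$-shallow* if $e_m(w)\le N^{1/4}$ for all integers $m\in[N/4,2pN]$.

**Lemma 3.4.** *(1) Let $n$ be admissible, let $q\ge p^2$ be a power of $p$, and let $m^*$ be an integer with $2(m^*-n)\equiv1\pmod q$. If $e_m(w)\le\min(v(m-m^*),\sqrt q/2)$ for all $m\in Z(n)$, then $n$ is adapted to $w$.*

*(2) If $N$ is large and $w$ is $N$-shallow, every number in $[N/2,2N]$ is within $O(N^{1/2})$ of an integer adapted to $w$.*

*(3) If $N$ is large, every $w$ is $N$-shallow or $10pN$-shallow.*

**Proof.** (1) If $|m-n|\le q/4$, then $v(m-m^*)=v(2(m-n)-1)$. If this equals $t\ge1$, then $|m-n|\ge(p^t-1)/2\ge\max(4t,t^2)$. If $|m-n|>q/4$, use the bound $\sqrt q/2$.

(2) Let $m^*$ maximize $e_m(w)$ on $[N/4,2pN]$, and take $q\in[4N^{1/2},4pN^{1/2})$. By (1), every admissible $n\in[N/2,2N]$ with $2(m^*-n)\equiv1\pmod q$ is adapted to $w$.

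(3) The two ranges of $m$ are disjoint, and distinct positive integers of size $O(N)$ have $v(m-m')=O(\log N)$. $\square$

We write $n\approx N$ for $n=N+O(N^{1/2})$.

## Section 4: Walls

By the *sign* of a real number we mean one of $-,0,+$. Both propositions of this section hold equally with $b$ in place of $a$.

**Proposition 4.1.** *If $n$ is admissible, the sign of $\alpha-\sigma_n(w)$ is constant on each connected component of $w^{-1}(V_n)\subset X$.*

The second kind of wall lies near a classical weight. For large $m$, put $k=k(m)$, $R=\lfloor m^{1/5}\rfloor$ and $s=w-w_m$. Let $D_m$ be the open disc $v(s)>R$. Let $\zeta_m$ and $\zeta_m'$ be the Gauss points of the discs $v(s)\ge R$ and $v(s)\ge R+1$. On $w^{-1}(D_m)$ define
$$y_a=a/p^{(k-2)/2},\qquad\mathcal L_a=(y_a-y_a^{-1})/s.$$
Since $(k-2)/2=(p-1)m/2+O(1)$ and $\gamma p/(p-1)=(p-1)/2$, the number $\theta$ below is less than $-R$.

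**Proposition 4.2.** *Let $n$ be adapted to $\zeta_m$, with $d(m)<n\le m/2$, and put $\theta=\sigma_n(\zeta_m)-(k-2)/2-R$. The sign of $v(\mathcal L_a)-\theta$ is constant on each connected component of $w^{-1}(D_m)$. On a component where it is positive, $\alpha<k$ and $(y_a^2-1)/s$ is holomorphic.*

We first construct the auxiliary eigencurves. Choose a prime $\ell\equiv3\pmod4$, $\ell>3$, such that $p$ splits in $\mathbb Q(\sqrt{-\ell})$, and let $\psi$ be a canonical Hecke character of that field. Let $\chi$ run over the anticyclotomic characters of $\ell$-power order and conductor. The theta series $f$ of $\psi^{r+1}\chi$ is ordinary of weight $r+2$. Its character is trivial or quadratic, and equals $1$ at $p$. The primes above $p$ have infinite order in the anticyclotomic $\mathbb Z_\ell$-extension, so the reduction $\lambda\in\overline{\mathbb F}_p^\times$ of the unit root of $f$ takes infinitely many values. Choose one $f$ for each $\lambda$.

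Let $\mathcal S_\lambda$ be the family over $W$ of overconvergent forms with the tame level and character of $f$ and with residual representation $\bar\rho_f\otimes\omega^{r'}$. This representation is absolutely irreducible. At $p$ it is reducible with Serre weight $\mathrm{Sym}^r\otimes\det^{r'}$, where $2\le r\le p-5$. The ghost theorem therefore applies, and says:

> At every weight, the positive slopes of $U_p$ on $\mathcal S_\lambda$ are the positive ghost slopes, each repeated a fixed number of times.

This is [LTXZ 23, Theorem 1.3]. For a quadratic character one uses the general form described in Remark 1.4(1) there.

The residual representation at $p$ determines $\lambda$. We discard the finitely many $\lambda$ for which its semisimplification is $\bar\rho_{\mathfrak p}$ or $\bar\rho_{\bar{\mathfrak p}}$. Proposition 1.3 then gives:

$(*)$ *If $x\in X(\mathbb C_p)$ has non-special weight, then $a(x)$ is not an eigenvalue of positive slope on $\mathcal S_\lambda$ at $w(x)$.*

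For algebraic $x$ this is immediate. It follows that the Fredholm determinant of $U_p$, evaluated at $(w,1/a)$, is a nonzero function on $X$ when $\alpha>0$. Its zeros are algebraic, which gives $(*)$ in general.

**Lemma 4.3.** *Let $g,u$ be nonzero meromorphic functions on a connected open set $X'\subset X$. Suppose that at each type 2 point $\xi$ where $|g|=1$ and $g$ has nonconstant reduction, the following holds for constants $c$ in infinitely many residue classes. There is an analytic function $\Phi$ on $X'$, all of whose zeros have special weight, such that $\Phi\equiv(u(g-c))^\nu$ at $\xi$ for some $\nu\ge1$. Then $v(g)$ has constant sign.*

**Proof.** Otherwise some path contains an endpoint of the zero set of $v(g)$, and that endpoint is such a point $\xi$. All but finitely many directions at $\xi$ are open discs in $X'$ containing no zero or pole of $u$ and no point of special weight. The last assertion holds because the special weights in a closed disc lie in a compact subset of $\mathbb C_p$. For all but finitely many residue classes of $c$, the reduction of $g-c$ vanishes in one of these directions. Then $\Phi$ has a zero in that disc, a contradiction. $\square$

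**Proof of Proposition 4.1.** Over $V_n$, form $\prod(Y-t/h_n)$, where $t$ runs over the eigenvalues of slope $\sigma_n$ on $\mathcal S_\lambda$. Its coefficients are analytic and bounded by $1$, so its reduction is constant. The roots of this reduction will be called the *residues of the $n$th slope*.

These residues take infinitely many values as $\lambda$ varies. Indeed, let $k'$ correspond to $n$ in (G4). The Hida family of $f$ has a member of weight $k'$ with character $\omega^{-r'}$ at $p$. The newform attached to its twist by $\omega^{r'}$ lies in $\mathcal S_\lambda$. Its eigenvalue is $p^{k'-1}$ times a unit reducing to $\lambda^{-1}$. Its weight lies in $V_n$ and does not depend on $\lambda$.

For a lift $c$ of one of the residues, let $\Phi=\prod(a-t)$, the product being over the eigenvalues with $t\equiv ch_n$. By $(*)$, Lemma 4.3 applies with $g=a/h_n$ and $u=h_n$. $\square$

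**Proof of Proposition 4.2.** The second assertion follows at once from $v(\mathcal L_a)>\theta$. We prove the first in three steps.

*Step 1.* The closed disc $v(s)\ge R$ contains no $w_{m'}$ with $m'\ne m$ a positive integer of size $O(m)$. By (G2) and (G3), $d(m)$ and $2m-d(m)$ are vertices throughout this disc. The slopes between them cut out a finite free summand $\mathcal M$ of $\mathcal S_\lambda$.

The fiber of $\mathcal M$ at $w_m$ is the classical space of slope $(k-2)/2$. It consists of $p$-new forms, because a $p$-old form with this residual representation has $T_p$-slope at most $(k-1)/(p+1)$; this is Gouvêa's bound, proved in [LTXZ 23]. So $y=U_p/p^{(k-2)/2}$ satisfies $y^2=1$ on the fiber, and $\mathcal L=(y-y^{-1})/s$ is an endomorphism of $\mathcal M$.

An eigenvalue of $y$ with $v(y)\neq0$ gives an eigenvalue of $\mathcal L$ of valuation $-|v(y)|-v(s)$. The others give valuation at least $-v(s)$. Thus the Newton polygon of $\det(1-Y\mathcal L)$ at $\zeta_m$ has a segment of slope $\theta$.

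Move from $\zeta_m$ toward $w_m$. Each $\sigma_i$ with $i\le2m$ changes at most as fast as $v(s)$, and hence so does each slope of $y$. So those valuations of $\mathcal L$ which are less than $-R$ at $\zeta_m$ do not initially increase. Neither do the valuations of the two coefficients at the ends of our segment. These coefficients therefore have no zeros on $D_m$. The valuations of the other coefficients can only increase, so the segment persists over all of $D_m$.

The residues of the eigenvalues of $p^{-\theta}\mathcal L$ on this segment are constant on $D_m$. Near $\zeta_m$, an eigenvalue belonging to the $n$th slope has $\mathcal L\equiv y/s$, and $h_n/s$ is a unit on $D_m$. So these residues include a fixed multiple of the residues of the $n$th slope, and they take infinitely many values as $\lambda$ varies. Fix a lift $c$ of one of them. Let $P(w,Y)$ be the characteristic polynomial of $y$ on the summand over $D_m$ where $p^{-\theta}\mathcal L\equiv c$.

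*Step 2.* We compare $P$ with $Q=Y^2-cp^\theta sY-1$. The constant term of $P$ is a unit on $D_m$, equal to $\pm1$ at $w_m$, so it has valuation zero. Where $v(s)<-\theta$, the roots of $P$ have valuations $\pm(\theta+v(s))$, and therefore half of them have each sign. Write $\deg P=2\nu$.

On the closed disc $v(s)\ge-\theta$, the polynomial $P$ has integral coefficients. At the Gauss point of that disc, all roots of its reduction are roots of the reduction of $Q$, which is irreducible. So $P$ and $Q^\nu$ have the same reduction on the whole disc.

*Step 3.* Let $g=p^{-\theta}\mathcal L_a$, and let $\xi$ be as in Lemma 4.3. Work over an algebraically closed complete extension of its residue field. For all but at most two residue classes of $c$, the quadratic map $Y\mapsto(Y-Y^{-1})/(p^\theta s)$ has no critical value in the open unit disc about $c$. The preimage of that disc is then a union of two disjoint open discs. Each contains one root of $Q$ and, by Step 2, $\nu$ roots of $P$. Neither contains $y_a(\xi)$, since the reduction of $g$ is nonconstant. Hence at $\xi$
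$$P(w,y_a)\equiv Q(w,y_a)^\nu=\bigl(p^\theta s\,y_a\,(g-c)\bigr)^\nu.$$
By $(*)$, Lemma 4.3 applies with $\Phi=P(w,y_a)$. $\square$

## Section 5: Comparison of the Two Slopes

For $x\in X$ define the normalized slopes
$$i(x)=\frac{\alpha(x)}{\gamma A(w(x))},\qquad j(x)=\frac{\beta(x)}{\gamma A(w(x))}.$$

**Lemma 5.1.** *Let $V$ be a finite intersection of sets $V_n$ with $n$ admissible, and let $w'\in V$. Every point of $X$ over $w'$ is joined within $w^{-1}(V)$ to a point over $\eta$, and conversely.*

**Proof.** By Lemma 3.4 there is an $n'$ adapted to $w'$, so large that $\alpha,\beta<\sigma_{n'}$ at the given point. By Proposition 4.1 these inequalities hold on its component in $w^{-1}(V\cap V_{n'})$. That component is therefore finite over $V\cap V_{n'}$ and maps onto it. $\square$

We call this *transporting* the point. It preserves the signs of $\alpha-\sigma_n$ and $\beta-\sigma_n$ for the integers $n$ involved.

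**Proposition 5.2.** *Let $0<\delta\le1/100$. Let $n$ and $n'\ge(1+10\delta)n$ be admissible, with $n$ large in terms of $\delta$. Then no point over $\Omega_n\cap\Omega_{n'}$ has $\beta\le\sigma_n$ and $\alpha\ge\sigma_{n'}$. The same holds with $\alpha$ and $\beta$ exchanged.*

**Proof.** Transporting such a point gives an $x$ over $\eta$ with $\beta(x)\le\sigma_n$ and $i:=i(x)\ge(1+5\delta)n$. We show that any such $x$ gives rise to another with $i$ at least doubled.

Let $q$ be a power of $p$ in $[i^{1/2},pi^{1/2})$. Choose $m$ with $2(m-n)\equiv1\pmod q$ and $d(m)\approx(1-3\delta)i$. Then $m\ge5i$, and $d(m)>n$, so $m\notin Z(n)$. By Lemma 3.4(1), $D_m\subset\Omega_n$.

Choose $n_1\approx(1-2\delta)i$, $n_2\approx(1-\delta)i$ and $n_3\approx m/2$ adapted to $\zeta'_m$, and hence to $\zeta_m$. Transport $x$ to a point $x'$ over $\zeta_m'$ with $\beta\le\sigma_n$ and $\alpha>\sigma_{n_2}$.

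We claim that some point over $\zeta'_m$ has $\beta\le\sigma_n$ and $v(y_a)\ge0$. Suppose $x'$ is not such a point. Then $v(\mathcal L_a(x'))>\theta$, where $\theta$ is attached to $n_1$ as in Proposition 4.2. On the component of $w^{-1}(D_m)$ through $x'$ we have $\alpha<k(m)$ and $\beta\le\sigma_n$, so it is finite over $D_m$. Moreover $y_a^2=1$ on its fiber over $w_m$. The norm of $y_a$ is thus a unit on $D_m$ of valuation zero. Evaluating it at $\zeta_m'$ proves the claim.

At the point just found, $\alpha\ge(k(m)-2)/2>\sigma_{n_3}$. Transporting it to $\eta$ gives a point with $\beta\le\sigma_n$ whose normalized slope at $\mathfrak p$ is at least $2i$.

Repeating this with the same $n$ gives points over $\eta$ with $\beta\le\sigma_n$ and $\alpha\to\infty$. Since $\sigma_n$ is bounded on $\Omega_n$, one of the weights $w_m$ used along the way has $k(m)-1>\sigma_n(w_m)$. Fix it. It is $N$-shallow for all large $N$, so we can transport our points to it while keeping $\beta\le\sigma_n$ and $\alpha\to\infty$. This contradicts Proposition 2.1. $\square$

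**Corollary 5.3.** *(1) On $X$ we have $j=O(i+1)$.*

*(2) If $N$ is large, $w(x)$ is $N$-shallow and $0.98N\le i(x)\le1.02N$, then $0.9N\le j(x)\le1.1N$.*

**Proof.** For (1), use Lemma 3.4(3) to choose a large $N\ge2i(x)$, of size $O(i(x)+1)$, for which $w(x)$ is $N$-shallow. Apply the proposition to adapted integers near $N$ and $3N/2$. For (2), apply it to adapted integers near $0.92N$ and $0.96N$, and then, with $\alpha$ and $\beta$ exchanged, near $1.04N$ and $1.08N$. $\square$

## Section 6: The Rigidity Theorem

Theorem 0.1 is an immediate consequence of the following result.

**Theorem 6.1.** *If $\alpha$ or $\beta$ is positive at some point of $X$, then $a^2=b^2$ on $X$.*

In particular $V(w,a)$ and $V(w,b)$ are unramified twists of each other. So along the whole family, the local Galois pseudocharacters at $\mathfrak p$ and $\bar{\mathfrak p}$ agree up to twist.

Suppose that $f=a^2-b^2$ is not identically zero. By symmetry and the minimum principle we may assume $\alpha>0$ everywhere. Let $X(N)=\{x\in X:i(x)\le N\}$. By Corollary 5.3(1), the part of $X(N)$ over a compact subset of $W$ is compact.

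**Lemma 6.2.** *There are constants $K>1$ and $c_0>0$ with the following property. Let $N$ be large, let $\mu$ be rational, and suppose that $h=v(f)-\mu\alpha$ is nonnegative on $X(KN)$. Then*
$$h(x)\ge c_0\,A(w(x))\,N/\log N\qquad\text{whenever }i(x)=N.$$

We prove this lemma in the next section. Granting it, we deduce the theorem.

**Proof of Theorem 6.1.** Let $\mu(N)$ be the infimum of $v(f)/\alpha$ on $X(N)$. It is nonnegative, and it is finite for large $N$ because $f\ne0$. Take rational numbers $0\le\mu\le\mu(KN)$ and $0\le\mu'\le\mu+c_0/(\gamma\log N)$.

The function $v(f)-\mu'\alpha$ is a positive multiple of the valuation of an analytic function. Consider it on the compact set $X(N)\cap\{v(w)\ge\varepsilon\}$, with $0<\varepsilon<1$. At a boundary point, either $i=N$ or $v(w)=\varepsilon$. In the first case the function is nonnegative by Lemma 6.2. In the second it is at least $-\mu'\gamma N\varepsilon$. Applying the minimum principle and letting $\varepsilon\to0$, we get $\mu(N)\ge\mu'$. Thus
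$$\mu(N)\ge\mu(KN)+\frac{c_0}{\gamma\log N}.$$
Since $\sum_{t\ge0}1/\log(K^tN)$ diverges, $\mu(N)$ is infinite. This contradiction proves the theorem. $\square$

## Section 7: Proof of Lemma 6.2

*Step 1: Reduction to shallow weights.* Assume the lemma when $w(x)$ is $N$-shallow, and suppose instead that $e_m(w(x))>N^{1/4}$ for some $m\in[N/4,2pN]$. Let $B$ be the disc $v(w-w_m)\ge\lfloor N^{1/5}\rfloor$. Its Gauss point $\zeta$ is $N'$-shallow for all $N'\in[N/(11p),11pN]$.

Choose $n_-\approx N/(10p)$ and $n_+\approx10pN$ adapted to $\zeta$. Then $m\notin Z(n_\pm)$, so $B\subset\Omega_{n_\pm}$ and $\sigma_{n_\pm}$ is constant on $B$. The set of points over $B$ with $\sigma_{n_-}<\alpha<\sigma_{n_+}$ contains $x$. By Proposition 4.1 it is compact, and its boundary lies over $\zeta$. The shallow case applies at each boundary point. The minimum principle gives the lemma at $x$, with new constants.

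*Step 2: Descent to weight space.* Now let $w(x)$ be $N$-shallow. Take $m^*$ and $q$ as in the proof of Lemma 3.4(2). Choose admissible $n_1\approx0.99N$ and $n_2\approx1.01N$ with $2(m^*-n_1)\equiv2(m^*-n_2)\equiv1\pmod q$.

Let $E$ be the component of $w^{-1}(V_{n_1}\cap V_{n_2})$ containing $x$. On it $\sigma_{n_1}<\alpha<\sigma_{n_2}$, so it is finite over $V_{n_1}\cap V_{n_2}$. Define
$$H(w')=\min\{h(x'):x'\in E,\ w(x')=w'\}.$$
A positive multiple of $h$ is the valuation of an analytic function. So $H$ is a minimum of positive multiples of the valuations of the coefficients of that function's characteristic polynomial. Hence $H$ is piecewise affine and superharmonic.

On $\Omega=\Omega_{n_1}\cap\Omega_{n_2}$, Lemma 3.1 gives $\sigma_{n_2}=O(A(w)N)$. So $H\ge0$ on $\Omega$ if $K$ is large enough. We must bound $H(w(x))$ from below.

*Step 3: The Steinberg points.* Call a hole of $\Omega_{n_1}$ or $\Omega_{n_2}$ *good* if its index $m$ lies in $[2N,3N]$. We claim that $H\ge N/5$ at the boundary point of a good hole, whenever that point lies in $\Omega$.

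Let $x'\in E$ lie over such a point. The segment from $w(x')$ to $\zeta'_m$ lies in $\Omega\cap D_m$. Lift it to a path in $E$ from $x'$ to a point $x''$ over $\zeta_m'$. By Lemma 3.1 and Corollary 5.3(2), both $i(x'')$ and $j(x'')$ lie in $[0.9N,1.1N]$.

Apply Proposition 4.2 with an adapted $n\approx m/4$; this is allowed since $2/(p+1)<1/4$. Because $m/4\le0.75N$ and $m\ge2N$, both $v(\mathcal L_a)$ and $v(\mathcal L_b)$ exceed $\theta$ at $x''$. So on the component $E'$ of $w^{-1}(D_m)$ containing $x'$ and $x''$, we have $\alpha,\beta<k(m)$, and
$$f/s=p^{k-2}(y_a\mathcal L_a-y_b\mathcal L_b)$$
is holomorphic. Thus $E'$ is finite over $D_m$, and it lies in $X(KN)$ if $K$ is large enough.

Apply the minimum principle to $h-v(s)$ on the part of $E'$ where $v(s)\ge R+1$. It gives $h\ge v(s)-R-1$ there. At $x'$ we have $v(s)\ge0.24N$, and the claim follows.

*Step 4: A comparison function.* Fix a large integer $l$, depending only on $p$, and take $N$ large in terms of $l$. Put
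$$\mathcal A=m^*+p^l\mathbb Z,\qquad B=\{v(w-w_{m^*})\ge l+1\},\qquad B'=\{v(w-w_{m^*})\ge l+2\}.$$
By Lemma 3.4(1), $n_1$ and $n_2$ are adapted to the Gauss points of $B$ and $B'$. The holes meeting $B$ are therefore those with $m\in\mathcal A$. For $m\in\mathcal A$ and $n\in\{n_1,n_2\}$, we have $|m-n|\ge M:=(p^l-1)/2$.

On $B$, set $u_m=e_m-l\ge0$ for $m\in\mathcal A$, and let $\bar u$ be the average of $e_z-l$ over $z\in m^*+p^l\mathbb Z_p$. Then $\bar u\le1/(p-1)\le1/10$ on $B$, and $\bar u\ge1/p$ on $B'$. The proof of Lemma 3.1 shows that for any set $I$ of $L$ consecutive elements of $\mathcal A$,
$$\sum_{m\in I}(u_m-\bar u)=\max_{m\in I}u_m+O(\log2L),\tag{1}$$
uniformly in $l$. Define
$$T=\sum_{n=n_1,n_2}\ \sum_{m\in\mathcal A\cap Z(n)}\frac{u_m}{|m-n|},\qquad\Lambda=\sum_{n=n_1,n_2}\ \sum_{m\in\mathcal A\cap Z(n)}\frac1{|m-n|}=O(\log N).$$

Cut each inner sum into blocks $I$ on which $m-n$ has constant sign and $2^tM\le|m-n|<2^{t+1}M$. Let $m_I$ maximize $u_m$ on $I$; the other $u_m$ in the block are $O(t+1)$. By (1) and partial summation,
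$$T-\Lambda\bar u=\sum_I\frac{u_{m_I}}{|m_I-n|}+O(1/M).\tag{2}$$

At the boundary point of the hole of $\Omega_n$ with index $m\in\mathcal A$, we have $u_m\ge|m-n|/5$. So the right side of (2) is at least $1/10-O(1/M)$ there. At a point to which $n_1$ and $n_2$ are adapted, $u_m\le|m-n|^{1/2}$, so the right side is $O(M^{-1/2})$.

Let $S$ be the average of the $u_m$ over $m\in\mathcal A\cap[2N,3N]$, and put
$$G=(\Lambda+\tfrac12)S-T=\tfrac12\bar u-(T-\Lambda\bar u)+(\Lambda+\tfrac12)(S-\bar u).$$
This function is harmonic near $B\cap\Omega$. By (1), the last term is $o(1)$ as $N\to\infty$ at adapted points and at the boundary points of holes that are not good. For $l$ large enough we conclude:

* $G=0$ at the Gauss point of $B$;
* $G\le0$ at the boundary point of each hole in $B$ that is not good;
* $G\le O(\log N)$ at the boundary point of each good hole in $B$;
* $G\ge1/(4p)$ at each point of $B'$ to which $n_1$ and $n_2$ are adapted.

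By Step 3 there is a constant $c_1>0$ such that $H-c_1(N/\log N)G\ge0$ on the boundary of $B\cap\Omega$. By the minimum principle this holds on all of $B\cap\Omega$. Hence $H\ge c_1N/(4p\log N)$ at the Gauss point of $B'$, and also at $w(x)$ if $w(x)\in B'$.

*Step 5: Weights outside $B'$.* For $0<t\le l+2$, let $\xi_t$ be the Gauss point of the disc $v(w-w_{m^*})\ge t$. These points lie in $\Omega$. On any open disc contained in $\Omega$, the function $H$ is at least its value at the boundary point. It follows that $H(\xi_t)$ is concave between consecutive integers.

Let $t\le l+1$ be a positive integer. Apart from the two directions along our path, exactly $p-1$ directions at $\xi_t$ contain points $w_m$. In each of them the holes begin at distance at least $1/4$, because $n_1,n_2$ are adapted to $\xi_{l+2}$. Along that initial stretch $H$ is concave and nonnegative, so its slope at $\xi_t$ is at least $-4H(\xi_t)$. Likewise its slope in the direction of decreasing $t$ is at least $-H(\xi_t)$.

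The sum of all the slopes at $\xi_t$ is at most zero. Therefore $H(\xi_{t+1})\le4p\,H(\xi_t)$. With Step 4 and concavity, this gives a constant $c_2>0$ such that
$$H(\xi_t)\ge c_2\min(1,t)\,N/\log N\qquad(0<t\le l+2).$$

Finally, suppose $t=v(w(x)-w_{m^*})<l+2$. By the choice of $m^*$, either $w(x)=\xi_t$, or $w(x)$ lies in an open disc attached at $\xi_t$ that contains no hole. So $h(x)\ge H(w(x))\ge H(\xi_t)$. Since $A(w(x))\le2\min(1,t)$, Lemma 6.2 follows. $\square$

## Section 8: Examples of $p$-adically Rigid Classes

Let $\pi$ be a Bianchi newform of level prime to $p$, with Hecke eigenvalues $t_{\mathfrak q}$. For any $p$-stabilization we have $t_{\mathfrak p}/\sqrt{\epsilon(\mathfrak p)}=a+p^{k-1}/a$, and similarly at $\bar{\mathfrak p}$. By Theorem 0.1, all the non-ordinary stabilizations of $\pi$ are rigid unless
$$t_{\mathfrak p}^2/\epsilon(\mathfrak p)=t_{\bar{\mathfrak p}}^2/\epsilon(\bar{\mathfrak p}).\tag{3}$$
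This condition does not depend on the embedding of the coefficients.

**Proof of Corollary 0.2.** Let $\rho$ be an $\ell$-adic representation attached to $\pi$, and let $\tau$ be the nontrivial automorphism of $F$. Since $\pi$ is not CM, we may choose $\rho$ so that $\mathrm{Ad}\,\rho$ has Zariski dense image in $SO_3$ [ACC+ 23, §7.1].

If $\mathrm{Ad}\,\rho\cong\mathrm{Ad}\,\rho^\tau$, then $\pi^\tau$ is a twist of $\pi$. By [Lapid-Rogawski 98], a non-CM form with this property is a twist of a base change, contrary to hypothesis. So by Goursat's lemma the image of $\mathrm{Ad}\,\rho\times\mathrm{Ad}\,\rho^\tau$ is Zariski dense in the connected group $SO_3\times SO_3$.

Equation (3) says that the two traces agree at $\mathrm{Frob}_{\mathfrak p}$. The locus where they agree is a proper subvariety, so it has Haar measure zero in the image. By the Chebotarev density theorem, (3) holds only for a set of primes of density zero. $\square$

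**Theorem 8.1.** *Let $p\ge11$ split in $F$. The following classical eigenpackets are $p$-adically rigid.*

*(1) Any eigenpacket whose slopes at $\mathfrak p$ and $\bar{\mathfrak p}$ differ.*

*(2) Any eigenpacket of weight $k>2$ that is Steinberg at $\mathfrak p$ and unramified at $\bar{\mathfrak p}$.*

*(3) For $F=\mathbb Q(\sqrt{-1})$ and $p=13$, the three non-ordinary stabilizations of the newform attached to the elliptic curve $y^2=x^3+\sqrt{-1}\,x+1$, including the one with both slopes equal to $1$.*

**Proof.** Part (1) is immediate from Theorem 0.1.

In (2) we have $a^2=p^{k-2}$, so the eigenpacket is not ordinary. If also $b^2=p^{k-2}$, the Satake parameters at $\bar{\mathfrak p}$ would have ratio $p$. This is impossible for an unramified component of a cuspidal representation, since that component is generic.

In (3), the curve is modular by [Caraiani-Newton 23]. It has non-integral $j$-invariant, hence no CM, and it has good reduction above $13$. Sending $\sqrt{-1}$ to $5$ and to $8$ in $\mathbb F_{13}$ gives curves with $8$ and $16$ points. The two Hecke eigenvalues are thus $6$ and $-2$, and equation (3) fails. $\square$

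## References

[ACC+ 23] Allen, P., Calegari, F., Caraiani, A., Gee, T., Helm, D., Le Hung, B., Newton, J., Scholze, P., Taylor, R. and Thorne, J., Potential automorphy over CM fields, Ann. of Math. 197 (2023).

[AHTW 26] A'Campo, L., Hevesi, B., Thorne, J. and Whitmore, D., Local-global compatibility of automorphic Galois representations over CM fields at $p$, arXiv:2607.11763.

[An 24] An, J., Slope distributions of $\mathcal L$-invariants for modular forms, arXiv:2411.03278.

[Ardakov-Wadsley 14] Ardakov, K. and Wadsley, S., Verma modules for Iwasawa algebras are faithful, Münster J. Math. 7 (2014).

[Ash-Pollack-Stevens 08] Ash, A., Pollack, D. and Stevens, G., Rigidity of $p$-adic cohomology classes of congruence subgroups of $GL(n,\mathbb Z)$, Proc. London Math. Soc. 96 (2008).

[Baker-Payne-Rabinoff 13] Baker, M., Payne, S. and Rabinoff, J., On the structure of non-Archimedean analytic curves, Contemp. Math. 605 (2013).

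[Barrera-Williams 21] Barrera Salazar, D. and Williams, C., Families of Bianchi modular symbols: critical base-change $p$-adic $L$-functions and $p$-adic Artin formalism, Selecta Math. 27 (2021).

[Bergdall-Pollack 19] Bergdall, J. and Pollack, R., Slopes of modular forms and the ghost conjecture, Int. Math. Res. Not. (2019), 1125-1144.

[Calegari-Mazur 09] Calegari, F. and Mazur, B., Nearly ordinary Galois deformations over arbitrary number fields, J. Inst. Math. Jussieu 8 (2009), 99-177.

[Caraiani-Newton 23] Caraiani, A. and Newton, J., On the modularity of elliptic curves over imaginary quadratic fields, arXiv:2301.10509.

[Chenevier 04] Chenevier, G., Familles $p$-adiques de formes automorphes pour $GL_n$, J. reine angew. Math. 570 (2004).

[Colmez 08] Colmez, P., Représentations triangulines de dimension 2, Astérisque 319 (2008).

[Emerton 06] Emerton, M., On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms, Invent. Math. 164 (2006).

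[Fu 24] Fu, W., Sharp bounds for multiplicities of Bianchi modular forms, Ann. of Math. 200 (2024); numbering as in arXiv:2201.11190.

[Garnier 95] Garnier, L., Théorèmes de division sur $\widehat{\mathcal D}^{(0)}$ et applications, Bull. Soc. Math. France 123 (1995).

[Harder 87] Harder, G., Eisenstein cohomology of arithmetic groups. The case $GL_2$, Invent. Math. 89 (1987), 37-118.

[Kedlaya-Pottharst-Xiao 14] Kedlaya, K., Pottharst, J. and Xiao, L., Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules, J. Amer. Math. Soc. 27 (2014).

[Kisin 03] Kisin, M., Overconvergent modular forms and the Fontaine-Mazur conjecture, Invent. Math. 153 (2003).

[Lapid-Rogawski 98] Lapid, E. and Rogawski, J., On twists of cuspidal representations of $GL(2)$, Forum Math. 10 (1998).

[LTXZ 22] Liu, R., Truong, N. X., Xiao, L. and Zhao, B., A local analogue of the ghost conjecture of Bergdall-Pollack, Peking Math. J.; arXiv:2206.15372.

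[LTXZ 23] Liu, R., Truong, N. X., Xiao, L. and Zhao, B., Slopes of modular forms and geometry of eigencurves, arXiv:2302.07697.

[Rawson 24] Rawson, J., Computing tangent spaces to eigenvarieties, preprint, 2024.

[Serban 19] Serban, V., A finiteness result for $p$-adic families of Bianchi modular forms, arXiv:1902.03217.
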